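\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\theoremstyle{remark}
\newtheorem{exc}{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\pp}{\mathbf{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\dual}{\mathbf{D}}
\newcommand{\ch}{\mathrm{H}}
\newcommand{\cat}[1]{\mathsf{#1}}
\newcommand{\hol}{\mathsf{Hol}}
\newcommand{\mtm}{\mathsf{MTM}}
\newcommand{\mts}{\mathsf{MTS}}
\newcommand{\defm}{\mathsf{Def}}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\hmm}{Hom}
\DeclareMathOperator{\enm}{End}
\DeclareMathOperator{\mor}{Mor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

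\title[Grading and duality for holonomic D-modules]{Noncommutative
deformations of holonomic D-modules: \\ grading and duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the noncommutative deformations of a finite family of simple
holonomic D-modules on a smooth quasi-projective complex variety. The
supports are arbitrary, and the singularities may be irregular.

In the first part, we prove that the pro-representing hull is the
completion of a finitely presented, positively graded algebra. Its
generators and relations have degree at most $2d+r^2-1$, where $d$
bounds the dimensions of the supports and $r$ bounds the generic ranks.

In the second part, we construct an antilinear anti-equivalence of the
category of all holonomic D-modules that fixes every simple object.

\emph{Applications.} The versal deformation space of any semisimple
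holonomic D-module is a weighted homogeneous cone. For simple holonomic
modules $M$ and $N$, the spaces $\ext^n(M,N)$ and $\ext^n(N,M)$ have the
same dimension. A finite quiver is the Ext quiver of a family of simple
holonomic modules over a Weyl algebra if and only if it is symmetric.
\end{abstract}

\maketitle

\section*{Introduction}

Noncommutative deformations of a finite family of modules were
introduced in Laudal \cite{laud02}. For a family of simple modules, the
pro-representing hull describes all iterated extensions of the members
of the family. The theory was extended to quasi-coherent sheaves, and in
particular to D-modules, in Eriksen \cite{erik10}. The hull is then a
quotient of a formal matrix ring by finitely many power series, whose
terms are found one order at a time from generalized Massey products.

Nothing in this construction says that the process can be made to stop.
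It does stop in the example computed in \cite{erik10}: for the D-module
$\sO_X$ on an elliptic curve, the only relation is $t_1t_2-t_2t_1$. We
shall prove that, in suitable coordinates, the relations are weighted
homogeneous polynomials of explicitly bounded degree for \emph{every}
family of simple holonomic D-modules. We shall also prove that the hull
has a symmetry that reverses all extensions.

Results of the first kind are known for local systems, that is, for
regular holonomic D-modules that are coherent over $\sO_X$. On a compact
K\"ahler manifold, the deformation space of a semisimple local system is
a quadratic cone, see Goldman, Millson \cite{gm88} and Simpson
\cite{simp92}. On open varieties, weights were used for the trivial
local system in Morgan \cite{morg78}, for finite monodromy in Kapovich,
Millson \cite{km98}, for variations of mixed Hodge structure in
Lef\`evre \cite{lef19}, and for semisimple local systems with unitary
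local monodromy in Pridham \cite{prid11}. The work closest to ours is
Bakker, Brunebarbe, Tsimerman \cite{bbt24}, where mixed twistor
D-modules are used to put mixed twistor structures on the commutative
deformation rings of local systems. None of these results covers
irregular singularities, or extensions between modules with different
supports.

Let $X$ be a smooth quasi-projective variety over $\C$, and let
$\hol(X)$ be the category of holonomic algebraic $\sD_X$-modules. A
simple object $M$ of $\hol(X)$ is the minimal extension of an
irreducible connection on a smooth dense open subset of its support. We
write $d(M)$ for the dimension of the support and $r(M)$ for the rank of
this connection.

In section \ref{s:defm}, we recall how the hull is obtained from
universal extensions. In sections \ref{s:mtm} and \ref{s:ext}, we recall
the theory of twistor D-modules of Sabbah \cite{sab05} and Mochizuki
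\cite{moc11}, \cite{moc15}, which is our main tool, and use it to put
weights on $\ext$ groups. We bound these weights in section
\ref{s:bound}, and we grade the hull in section \ref{s:graded}.

\begin{ithm} \label{i:hull}
Let $\sM=\{M_1,\dots,M_p\}$ be a family of pairwise non-isomorphic
simple holonomic $\sD_X$-modules, with $d(M_i)\le d$ and $r(M_i)\le r$
for all $i$. Then the pro-representing hull of the noncommutative
deformation functor $\defm_{\sM}$ is the completion $\prod_k A_k$ of a
graded algebra $A=\bigoplus_{k\ge0}A_k$ with $A_0=\C^p$. The algebra $A$
has a presentation over $\C^p$ by finitely many homogeneous generators
and relations, all of degree at most
\[ 2d+r^2-1. \]
\end{ithm}

The bound does not depend on $X$, on the number of modules, on their
singular loci or on their irregularity. As a consequence, the
commutative hull of any semisimple holonomic module is defined by
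weighted homogeneous polynomials with the same degree bound, see
corollary \ref{c:cone}.

In section \ref{s:dual}, we consider all simple modules at once. The
holonomic duality $\dual$ reverses extensions, but it also changes the
simple modules, since it inverts monodromy and changes the sign of
exponential factors. We show that extensions can be reversed while every
simple module is kept in place.

\begin{ithm} \label{i:dual}
There is an antilinear equivalence $\sigma:\hol(X)^{op}\to\hol(X)$ such
that $\sigma(M)\cong M$ for every simple holonomic $\sD_X$-module $M$.
In particular,
\[ \dim\ext^n_{\sD_X}(M,N)=\dim\ext^n_{\sD_X}(N,M) \]
for all simple holonomic modules $M,N$ and all $n$. Moreover, the
algebra $A$ in theorem \ref{i:hull} has a graded antilinear
anti-automorphism that fixes the idempotents of $\C^p$.
\end{ithm}

Thus the category of all holonomic D-modules shares two basic features
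with the category $\mathcal O$ of a semisimple Lie algebra: a positive
grading, and a duality that preserves simple objects. The equality of
dimensions is clear when $M$ and $N$ are self-dual. For local systems on
a projective variety, it follows from Poincar\'e duality and the hard
Lefschetz theorem of \cite{simp92}. To our knowledge it is new in
general, and it is false on compact complex manifolds. The grading and
the functor $\sigma$ depend on choices, and we do not claim that
$\sigma^2$ is isomorphic to the identity.

In section \ref{s:example}, we give examples, and we prove that symmetry
is the only restriction on the tangent spaces of the functors
$\defm_{\sM}$. The \emph{Ext quiver} of $\sM$ has vertices $1,\dots,p$
and $a_{ij}=\dim\ext^1(M_i,M_j)$ arrows from $i$ to $j$. It is
\emph{symmetric} if $a_{ij}=a_{ji}$ for all $i,j$.

\begin{ithm} \label{i:quiver}
A finite quiver is the Ext quiver of a family of pairwise non-isomorphic
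simple holonomic modules over some complex Weyl algebra if and only if
it is symmetric.
\end{ithm}

The principle that weights produce graded versions of categories goes
back to Beilinson, Ginzburg, Soergel \cite{bgs96}. Our graded category
$\cat C$ is in the spirit of the graded sheaves of Ho, Li \cite{hl22},
and the use of twistor structures on $\ext$ groups in deformation theory
appears in \cite{bbt24}. The additional ingredients here are the uniform
bound on weights and the use of the Hermitian adjoint to construct
$\sigma$.

\section{Noncommutative deformations of holonomic D-modules}
\label{s:defm}

Let $X$ be a smooth quasi-projective variety over $\C$. We refer to
\cite{htt08} for standard facts on D-modules, and write $\ext^n$ for
$\ext^n_{\sD_X}$. Holonomic modules have finite length, and the $\ext$
groups between them have finite dimension. In particular, $\enm(M)=\C$
if $M$ is simple. By Beilinson \cite{beil87}, these $\ext$ groups agree
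with the Yoneda groups of $\hol(X)$.

Let $\cat a_p$ be the category of finite dimensional $\C$-algebras $R$
with homomorphisms $\C^p\to R\to\C^p$ that compose to the identity, such
that $I(R)=\ker(R\to\C^p)$ is nilpotent. We write $e_1,\dots,e_p$ for
the primitive idempotents of $\C^p$, $\C_1,\dots,\C_p$ for the simple
modules, and $R_{ij}=e_iRe_j$.

Fix a family $\sM=\{M_1,\dots,M_p\}$ of pairwise non-isomorphic simple
holonomic modules. A \emph{lifting} of $\sM$ to $R$ is a quasi-coherent
left $\sD_X$-module $M_R$ with a commuting right action of $R$, together
with isomorphisms $M_R\otimes_R\C_i\cong M_i$, such that
\begin{equation} \label{e:free}
M_R(U)\cong\bigoplus_{i,j}M_i(U)\otimes_{\C}R_{ij}
\end{equation}
as right $R$-modules for all affine open $U\subseteq X$. The isomorphism
classes of liftings form the functor $\defm_{\sM}$ of \cite{erik10},
computed on the cover by all affine open subsets. A
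\emph{pro-representing hull} is an algebra $H$ in the pro-category of
$\cat a_p$, with a smooth morphism $\mor(H,-)\to\defm_{\sM}$ that is
bijective on algebras $R$ with $I(R)^2=0$. It is unique up to
isomorphism.

Let $\hol(\sM)$ be the Serre subcategory of $\hol(X)$ generated by
$\sM$, and let $\hol_n(\sM)$ consist of its objects of Loewy length at
most $n$. Put $P_{i,1}=M_i$, and let $P_{i,n+1}$ be the universal
extension
\[ 0\to\bigoplus_j\ext^1(P_{i,n},M_j)^{\vee}\otimes M_j\to P_{i,n+1}\to
P_{i,n}\to0. \]
We write $P_n=\bigoplus_iP_{i,n}$ and $H_n=\enm(P_n)^{op}$. The
following result is known, see Laudal \cite{laud02} and Kawamata
\cite{kaw18}. We include a proof in the form that we need.

\begin{prop} \label{p:hull}
The module $P_{i,n}$ is a projective cover of $M_i$ in $\hol_n(\sM)$,
and $\hmm(P_n,-)$ is an equivalence from $\hol_n(\sM)$ to the category
of finite dimensional left $H_n$-modules. The algebra
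$H=\varprojlim H_n$ satisfies $H_n=H/I(H)^n$, and is a pro-representing
hull of $\defm_{\sM}$.
\end{prop}
\begin{proof}
By Gabriel \cite{gab62}, chapter IV, the length category $\hol(\sM)$ is
equivalent to the category of finite dimensional discrete modules over a
pseudo-compact algebra $H$ with radical $I$ and $H/I=\C^p$. The groups
$\ext^1(M_i,M_j)$ have finite dimension, so $H$ is a quotient of the
completed path algebra of a finite quiver. We have
$\ext^1_H(He_i/I^ne_i,\C_j)=\hmm_H(I^ne_i,\C_j)$. Hence the universal
extension of $He_i/I^ne_i$ is $He_i/I^{n+1}e_i$, and $P_{i,n}$
corresponds to $He_i/I^ne_i$. It remains to show that $H$ is a hull.

Flat modules over an Artinian ring are projective, and projective
modules are determined by their tops. So (\ref{e:free}) holds for all
affine $U$ if and only if $M_R\otimes_R-$ is exact. In this case $M_R$
lies in $\hol(\sM)$. Liftings therefore correspond to $H$-$R$ bimodules
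$B$, projective over $R$, with isomorphisms $B\otimes_R\C_i\cong\C_i$.
There are isomorphisms $e_iB\cong e_iR$ compatible with these, and the
action of $H$ becomes a morphism $H\to R$. Thus $\defm_{\sM}(R)$ is the
quotient of $\mor(H,R)$ by the conjugation action of
$1+\bigoplus_iI(R)_{ii}$. Elements of this group lift along surjections,
and they act trivially when $I(R)^2=0$.
\end{proof}

\section{Mixed twistor D-modules} \label{s:mtm}

A \emph{mixed twistor structure}, in the sense of Simpson \cite{simp97},
is a vector bundle $V$ on $\pp^1$ with a finite increasing filtration
$W$ by subbundles, such that $\gr^W_wV$ is a direct sum of copies of
$\sO(w)$ for all $w$. These objects form a Tannakian category $\mts$
over $\C$, with simple objects $\sO(w)$ for $w\in\Z$. Its fibre functor
$\omega$ is the fibre at $1\in\pp^1$.

For a smooth quasi-projective variety $X$, let $\mtm(X)$ be the category
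of algebraic mixed twistor D-modules on $X$, see Mochizuki \cite{moc15}.
We call an object \emph{purely imaginary} if its pure subquotients are
$\sqrt{-1}\,\R$-wild in the sense of \cite{moc11}, that is, if their KMS
spectra lie in $\R\times\sqrt{-1}\,\R$. These objects form a Serre
subcategory. We shall only use the following properties. Property (T2)
is \cite{moc11}, theorem 19.4.1, applied to the minimal extension of $M$
to a smooth projective compactification of $X$. For the others, see
\cite{moc11}, chapters 17--19, and \cite{moc15}, especially chapters 4,
7, 11, 13 and 14.

\begin{enumerate}
\item[(T1)] The category $\mtm(X)$ is Abelian, and $\mtm(pt)=\mts$.
Objects have a finite weight filtration $W$, and morphisms are strict.
The pure objects of a given weight form a semisimple category, whose
simple objects have irreducible support. There is an exact faithful
functor $\omega:\mtm(X)\to\hol(X)$, denoted by $\Xi_{DR}$ in
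\cite{moc15}. The external product $\boxtimes$ is exact, adds weights
and commutes with $\omega$. In particular, $\mts$ acts on $\mtm(X)$.

\item[(T2)] For every simple $M\in\hol(X)$, there is a purely imaginary
object $T_M$, pure of weight $0$, with $\omega T_M\cong M$.

\item[(T3)] The categories $D^b\mtm(X)$ admit the six operations, with
the usual adjunctions and localization triangles. The internal Hom is
$\Delta^!(\dual T\boxtimes T')$, where $\Delta$ is the diagonal, and
$\dual$ changes the sign of weights. If $f$ is projective and $T$ is
pure of weight $w$, then $\ch^qf_*T$ is pure of weight $w+q$. The
operations preserve complexes with purely imaginary cohomology, and on
these they commute with $\omega$.

\item[(T4)] Let $z$ be a regular function on $X$, and let $j$ be the
inclusion of $\{z\ne0\}$. There is an exact functor $\phi_z$ from
$\mtm(X)$ to the objects supported on $\{z=0\}$, which is the identity
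on the latter. It preserves purely imaginary objects, and on these it
lifts the unipotent vanishing cycle functor. If $T$ is pure of weight
$w$, then the weight filtration of $\phi_zj_*T$ is the monodromy
filtration, centred at $w+1$.

\item[(T5)] The Hermitian adjoint $T\mapsto T^*$ is an antilinear
equivalence from $\mtm(X)^{op}$ to $\mtm(X)$. It changes the sign of
weights, and there are natural isomorphisms
$(V\boxtimes T)^*\cong V^*\boxtimes T^*$ for $V\in\mts$, compatible with
associativity. If $T$ is pure of weight $0$, then a polarization gives
$T^*\cong T$.
\end{enumerate}

The restriction to purely imaginary objects is needed for the
compatibility with $\omega$. The six operations are built from
projective direct images, duality, external products and localizations
along hypersurfaces. Localizations and vanishing cycles are defined by
$V$-filtrations, whose graded pieces are indexed by KMS data
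$(a,\alpha)\in\R\times\C$. At the point $1\in\pp^1$, such a datum has
filtration index $a+2\,\mathrm{Re}\,\alpha$ and residue eigenvalue
$\alpha-\bar\alpha-a$. On $\R\times\sqrt{-1}\,\R$, the eigenvalue
determines $(a,\alpha)$ and the index is minus its real part. So the
$V$-filtration specializes to the Kashiwara--Malgrange filtration, and
the unipotent parts correspond.

For $V\in\mts$, we write $V^{\dagger}=(V^*)^{\vee}$. This defines an
antilinear tensor autoequivalence of $\mts$, with
$\sO(w)^{\dagger}\cong\sO(w)$.

\begin{lem} \label{l:mts}
The category $\mts$ has the following properties:
\begin{enumerate}
\item Every object of $D^b\mts$ is the direct sum of its shifted
cohomology objects.
\item There is a grading $\omega V=\bigoplus_w(\omega V)_w$ that splits
$W$, is natural in $V$, and is compatible with tensor products.
\item There are antilinear graded isomorphisms
$\gamma:\omega V\to\omega V^{\dagger}$, natural in $V$ and compatible
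with tensor products.
\end{enumerate}
\end{lem}
\begin{proof}
An extension of $\sO$ by $V$ in $\mts$ is the same as an extension of
$\sO$ by $W_0V$ as vector bundles. Hence
$\ext^1_{\mts}(V,V')=\ch^1(\pp^1,W_0(V^{\vee}\otimes V'))$. This is
right exact in $V'$, so the higher $\ext$ groups vanish, and (1)
follows.

The Tannakian group of $(\mts,\omega)$ is an extension of $\mathbf G_m$
by a pro-unipotent group, since the simple objects are the $\sO(w)$. The
extension splits by the Levi decomposition of pro-affine groups in
characteristic $0$, see Hochschild, Mostow \cite{hm69}. A splitting
gives (2).

By (2), the functors $V\mapsto\omega V$ and $V\mapsto\omega V^{\dagger}$
factor through $\gr^W$. The tensor category of semisimple objects of
$\mts$ is that of graded vector spaces, freely generated by the
invertible object $\sO(1)$. So any antilinear isomorphism
$\omega\sO(1)\to\omega\sO(1)^{\dagger}$ extends to $\gamma$.
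\end{proof}

We fix such a grading, such a $\gamma$, and an object $T_M$ for each
isomorphism class of simple holonomic modules. Let
$\cat T\subseteq\mtm(X)$ be the full subcategory of iterated extensions
of the objects $\sO(w)\boxtimes T_M$. These objects are simple by (T1).
Hence $\cat T$ is a Serre subcategory consisting of purely imaginary
objects. It is stable under $V\boxtimes-$ for $V\in\mts$, and under
$T\mapsto T^*$ by (T5).

\section{Extensions of mixed twistor D-modules} \label{s:ext}

Let $a:X\to pt$ be the structure map. For $T,T'\in\cat T$, we put
\[ R(T,T')=a_*\Delta^!(\dual T\boxtimes T'),\qquad
E^n(T,T')=\ch^nR(T,T')\in\mts. \]
By (T3), there are natural isomorphisms
\begin{equation} \label{e:adj}
\hmm_{D^b\mtm(X)}(V\boxtimes T,T')\cong\hmm_{D^b\mts}(V,R(T,T'))
\end{equation}
for $V\in D^b\mts$. The same formula computes $R\hmm_{\sD_X}$ for
holonomic modules, so
\begin{equation} \label{e:rank}
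\rk E^n(T,T')=\dim\ext^n(\omega T,\omega T').
\end{equation}
In particular $E^n=0$ for $n<0$, and $E^0(T,T')$ represents the functor
$V\mapsto\hmm(V\boxtimes T,T')$ on $\mts$.

If we apply $\omega$ to the evaluation morphism
$R(T,T')\boxtimes T\to T'$, we obtain linear maps
\[ \varepsilon^n:\omega E^n(T,T')\to\ext^n(\omega T,\omega T'). \]
They are natural in both variables, and commute with connecting
homomorphisms up to sign. If $F:V\boxtimes T\to T'[n]$ induces
$f:V\to E^n(T,T')$ by (\ref{e:adj}), then
$\varepsilon^n(\omega f(v))=\omega F(v\otimes-)$ for $v\in\omega V$.

\begin{prop} \label{p:eps}
The maps $\varepsilon^0$ and $\varepsilon^1$ are bijective for all
$T,T'\in\cat T$.
\end{prop}
\begin{proof}
By (\ref{e:rank}), it is enough to prove injectivity. Assume first that
$T$ and $T'$ are simple. If $\omega T\not\cong\omega T'$, then
$E^0(T,T')=0$. Otherwise $E^0(T,T')$ has rank one, and an isomorphism
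$\sO(w)\boxtimes T\to T'$ shows that $\varepsilon^0\neq0$.

Let $V=E^1(T,T')$. By lemma \ref{l:mts}, there is a morphism
$V[-1]\to R(T,T')$ that induces the identity on $\ch^1$. By
(\ref{e:adj}), it corresponds to an extension
\begin{equation} \label{e:univ}
0\to T'\to U\to V\boxtimes T\to0.
\end{equation}
The connecting map $E^0(T,V\boxtimes T)\to V$ is surjective, since its
composition with the unit $V\to E^0(T,V\boxtimes T)$ is the identity up
to sign. Both sides have the same rank by (\ref{e:rank}), so it is an
isomorphism. Hence $E^0(T,T')=E^0(T,U)$, and (\ref{e:rank}) gives
$\hmm(\omega T,\omega T')=\hmm(\omega T,\omega U)$. It follows that the
connecting map
\[ \omega V=\hmm(\omega T,\omega V\otimes\omega T)\to
\ext^1(\omega T,\omega T') \]
is injective. This map is $\varepsilon^1$, up to sign.

The general case follows by induction on the lengths of $T$ and $T'$,
using the long exact sequences. The injectivity of $\varepsilon^0$
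passes to extensions by left exactness. So $\varepsilon^0$ is always
bijective, and then the injectivity of $\varepsilon^1$ passes to
extensions by the four lemma.
\end{proof}

It follows that for any $T,T'\in\cat T$, the extension (\ref{e:univ})
lifts the universal extension of $\ext^1(\omega T,\omega T')\otimes
\omega T$ by $\omega T'$. Its class can also be viewed as a morphism
$T\to V^{\vee}\boxtimes T'[1]$. This lifts the universal extension of
$\omega T$ by $\ext^1(\omega T,\omega T')^{\vee}\otimes\omega T'$.

\begin{lem} \label{l:pos}
If $T\in\cat T$ has weights $\le0$ and $N$ is a simple holonomic module,
then $E^1(T,T_N)$ has weights $\ge1$.
\end{lem}
\begin{proof}
Otherwise there is a monomorphism $\sO(w)\to E^1(T,T_N)$ with $w\le0$.
By lemma \ref{l:mts} and (\ref{e:adj}), we obtain a non-split extension
$U$ of $\sO(w)\boxtimes T$ by $T_N$. The object $U$ has weights $\le0$,
and $T_N\to U/W_{-1}U$ is a monomorphism of pure objects of weight $0$.
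It has a retraction by (T1), so the extension splits. This is a
contradiction.
\end{proof}

\section{Bounds for the weights} \label{s:bound}

Let $Y$ be a smooth variety, let $D\subseteq Y$ be a divisor with simple
normal crossings, and let $K$ be a meromorphic connection with poles
along $D$. At a point of $D$, choose coordinates such that
$D=\{z_1\cdots z_m=0\}$. If $K$ has a \emph{good formal structure} at
this point, then after completion and a ramification $z_i=u_i^s$ for
$i\le m$, it becomes an iterated extension of rank one modules
\begin{equation} \label{e:good}
L=\widehat{\sO}[(u_1\cdots u_m)^{-1}]\,u^{\alpha}e^{\varphi}.
\end{equation}
Here $\alpha\in\C^m$, and $\varphi$ is either zero or a unit times
$u^{-\beta}$ with $0\ne\beta\in\Z_{\ge0}^m$. This is the only part of
the definition that we need. By the theorem of Kedlaya \cite{ked11} and
Mochizuki \cite{moc11}, chapter 16, any algebraic integrable connection
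on a smooth quasi-projective variety $U$ has a good formal structure at
all boundary points of some smooth projective compactification with
simple normal crossings boundary. This compactification can be chosen to
dominate a given one.

Let $Z=\{z=0\}$ be a component of $D$, with reduced equation $z$. We
write $\psi_zK$ for the $\sD_Z$-module of unipotent nearby cycles. Since
$z$ acts invertibly on $K$, it is also the module of unipotent vanishing
cycles.

\begin{lem} \label{l:psi}
If $K$ has rank $\rho$ and has a good formal structure at all points of
$D$, then $\psi_zK$ is torsion free over $\sO_Z$, of generic rank at
most $\rho$.
\end{lem}
\begin{proof}
The functor $\psi_z$ is exact and commutes with completion, which is
faithfully flat. We may take $z=z_1$. The completion of $K$ is a direct
summand of the direct image of its ramified pull-back, and nearby cycles
commute with finite direct images. At a general point of $Z$ we have
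$m=1$, so the ramification induces the identity on $Z$. It is therefore
enough to prove both claims for the module $L$ in (\ref{e:good}), along
$u_1=0$.

Let $V_0$ be the ring generated by $\widehat{\sO}$, $u_1\partial_1$ and
the $\partial_i$ with $i\ge2$. If $\varphi\neq0$ and $\beta_i>0$, then
$u_i\partial_i\varphi$ is a unit times $u^{-\beta}$. So repeated
application of $u_i\partial_i$ produces all powers of $u^{-\beta}$. If
$2\le i\le m$ and $\varphi$ has no pole along $u_i=0$, then $\partial_i$
produces all negative powers of $u_i$ from a sufficiently negative one.

If $\varphi$ has a pole along $u_1=0$, this shows that $L$ is finitely
generated over $V_0$. The Kashiwara--Malgrange filtration is then
constant, and the nearby cycles vanish. Otherwise, it shows that the
submodules
\[ u_1^k\,\widehat{\sO}[(u_2\cdots u_m)^{-1}]\,u^{\alpha}e^{\varphi},
\qquad k\in\Z, \]
are finitely generated over $V_0$. The operator $u_1\partial_1$ acts on
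the $k$'th quotient as $\alpha_1+k$. So these submodules form the
Kashiwara--Malgrange filtration, up to reindexing, and the quotients are
torsion free of rank one.
\end{proof}

\begin{prop} \label{p:loc}
Let $Y$ be a smooth quasi-projective variety, and let $j:U\to Y$ be the
inclusion of a smooth, connected, affine, locally closed subvariety of
dimension $e$. Let $T\in\mtm(U)$ be purely imaginary and pure of weight
$w$, such that $\omega T$ is a connection of rank $\rho\ge1$. Then
$j_*T\in\mtm(Y)$ has weights at most $w+e+\rho-1$.
\end{prop}
\begin{proof}
The functor $j_*$ is exact, since $j$ is an affine immersion. We use
induction on $e$, the case $e=0$ being clear. We may assume that $Y$ is
projective. By the theorem of Kedlaya and Mochizuki, $j$ factors through
a compactification $\tilde Y$ of $U$ on which $\omega T$ has a good
formal structure. By (T3), the functor $\ch^0\pi_*$ for the map
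$\pi:\tilde Y\to Y$ preserves upper bounds on weights. So we may assume
that $Y=\tilde Y$. Let $D=Y\setminus U$.

Let $S$ be a simple subquotient of $j_*T$. If its support meets $U$,
then it has weight $w$. Otherwise its support lies in a component $Z$ of
$D$. We replace $Y$ by an affine open subset that meets the support of
$S$, and on which $Z$ has a reduced equation $z$. By (T4), $S=\phi_zS$
is a subquotient of $\Phi=\phi_zj_*T$.

Choose a dense affine open subset $U'\subseteq Z$, disjoint from the
other components of $D$, on which $\omega\Phi$ is given by a connection.
Let $j':U'\to Y$ be the inclusion, and let $\Phi'=j'^*\Phi\in\mtm(U')$.
By lemma \ref{l:psi}, the morphism $\Phi\to j'_*\Phi'$ is injective, and
$\omega\Phi'$ has rank at most $\rho$. Hence $S$ is a subquotient of
$j'_*\gr^W_{w+1+k}\Phi'$ for some $k$. Let $\rho_k\ge1$ be the rank of
this graded piece of $\Phi'$.

By (T4), the weight filtration of $\Phi'$ is the monodromy filtration
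centred at $w+1$. A Jordan block contributes at most one to $\rho_k$,
and it contributes only if its size exceeds $|k|$. Therefore
\[ k+\rho_k\le(|k|+1)\rho_k\le\rho. \]
By induction, the weight of $S$ is at most
$(w+1+k)+(e-1)+\rho_k-1\le w+e+\rho-1$.
\end{proof}

\begin{thm} \label{t:bound}
Let $M$ and $N$ be simple holonomic $\sD_X$-modules. For every $n$, the
weights of $E^n(T_M,T_N)$ are at most
\[ b=d(M)+d(N)+r(M)\,r(N)-1. \]
\end{thm}
\begin{proof}
The object $K=\dual T_M\boxtimes T_N$ on $X\times X$ is purely imaginary
and pure of weight $0$. The module $\omega K=\dual M\boxtimes N$ is
simple, with support of dimension $d(M)+d(N)$ and generic rank
$r(M)r(N)$. For an open subset $O\subseteq X\times X$, let
$\ch^q(O,K)\in\mts$ be the cohomology of the direct image of $K|_O$ to a
point. We claim that it has weights at most $b$ for all $q$.

Assume first that $O$ is affine and meets the support of $K$. Let
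$j:O\to Y$ be a smooth projective compactification. Choose a smooth,
dense, affine open subset $U$ of the support of $K|_O$ on which
$\omega K$ is given by a connection, and let $\iota:U\to O$ be the
inclusion. Since $\omega K|_O$ is simple, $K|_O$ embeds in
$\iota_*\iota^*K$. So $j_*(K|_O)$ embeds in $(j\iota)_*\iota^*K$, and it
has weights at most $b$ by proposition \ref{p:loc}. By (T3),
$\ch^q(O,K)$ has weights at most $b+q$. It vanishes for $q>0$, since $O$
is affine. This proves the claim for affine $O$, and the Mayer--Vietoris
sequences of a finite affine cover prove it for any $O$.

The localization triangle of the diagonal gives an exact sequence
\[ \ch^{n-1}((X\times X)\setminus\Delta(X),K)\to E^n(T_M,T_N)\to
\ch^n(X\times X,K), \]
and the result follows.
\end{proof}

\section{Graded hulls} \label{s:graded}

Let $\cat C$ be the category with the same objects as $\cat T$, and with
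morphisms
\[ \hmm_{\cat C}(T,T')=\hmm_{\sD_X}(\omega T,\omega T')\cong
\omega E^0(T,T'). \]
It is equivalent to a full subcategory of $\hol(X)$. By lemma
\ref{l:mts}, its spaces of morphisms are graded by weight. Weights add
under composition, since composition is induced by the morphism
$E^0(T',T'')\otimes E^0(T,T')\to E^0(T,T'')$ in $\mts$ given by
(\ref{e:adj}). Morphisms that come from $\cat T$ have weight $0$.

Let $\sM$ be a family as in section \ref{s:defm}, and write
$T_i=T_{M_i}$.

\begin{lem} \label{l:lift}
There are epimorphisms $\cdots\to Q_{i,2}\to Q_{i,1}=T_i$ in $\cat T$
that lift $\cdots\to P_{i,2}\to P_{i,1}$. The kernel of
$Q_{i,n+1}\to Q_{i,n}$ is
$\bigoplus_jE^1(Q_{i,n},T_j)^{\vee}\boxtimes T_j$, and it has negative
weights. Moreover, every holonomic module is a quotient of a module
$\omega T$ and a submodule of a module $\omega T'$, with
$T,T'\in\cat T$.
\end{lem}
\begin{proof}
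Universal extensions lift to $\cat T$ by the remark following
proposition \ref{p:eps}. By induction, $Q_{i,n}$ has weights $\le0$, so
the kernel has negative weights by lemma \ref{l:pos}.

Any holonomic module lies in $\hol_n(\sM)$ for some $\sM$ and $n$. It is
therefore a quotient of a direct sum of copies of $P_n$. By the first
part of the proof of proposition \ref{p:hull}, applied to the opposite
category, the injective hulls of the $M_i$ in $\hol_n(\sM)$ are iterated
universal extensions of the type (\ref{e:univ}). So they lift to
$\cat T$ as well.
\end{proof}

Let $T\in\cat T$ be an object with $\omega T\in\hol_n(\sM)$. The functor
$\hmm_{\cat C}(Q_{j,n},-)$ is exact on such objects. Its value on
$\sO(w)\boxtimes T_l$ is zero if $l\ne j$, and is one-dimensional of
weight $w$ if $l=j$. Hence its weight $w$ part satisfies
\begin{equation} \label{e:mult}
\dim\hmm_{\cat C}(Q_{j,n},T)_w=[\,T:\sO(w)\boxtimes T_j\,],
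\end{equation}
where the right side is the multiplicity as a composition factor.

\begin{proof}[Proof of theorem \ref{i:hull}]
Let $b=2d+r^2-1$ and $Q_n=\bigoplus_iQ_{i,n}$. We grade
$H_n=\enm_{\cat C}(Q_n)^{op}$ by declaring the \emph{degree} to be minus
the weight. By lemma \ref{l:lift} and (\ref{e:mult}), all degrees are
non-negative, and the part of degree $0$ is $\C^p$. So $I(H_n)$ is the
part of positive degree.

Let $q:Q_{n+1}\to Q_n$ be the projection. The surjection
$H_{n+1}\to H_n$, $h\mapsto\bar h$, is determined by $qh=\bar hq$. It is
graded, since $q$ has weight $0$. Its kernel $I(H_{n+1})^n$ lies in
degrees $\ge n$. Define
\[ A_k=\varprojlim_n\,(H_n)_k,\qquad A=\bigoplus_{k\ge0}A_k. \]
Then $A\to H_n$ is surjective, and bijective in degrees less than $n$.
The hull is $H=\prod_kA_k$ by proposition \ref{p:hull}.

Let us bound the generators. We have $A_+/A_+^2\cong I(H_2)$. By lemma
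\ref{l:lift} and (\ref{e:mult}), the degrees in this finite dimensional
space are the weights of the $E^1(T_i,T_j)$. They are at most $b$ by
theorem \ref{t:bound}. Thus $A=F/J$, where $F$ is the path algebra of a
finite quiver with arrows of degrees between $1$ and $b$, and
$J\subseteq F_+^2$ is a homogeneous ideal. Each $F_k$ has finite
dimension. So it remains to show that $k\le b$ whenever $J$ has a
minimal generator of degree $k$.

For a homogeneous ideal $J'\subseteq F_+^2$, the graded group
$\ext^2_{F/J'}(\C^p,\C^p)$ is dual to $J'/(F_+J'+J'F_+)$, naturally in
$J'$. Fix $n>k$. For all $m\ge n$, the kernel of $F\to H_m$ agrees with
$J$ in degrees $\le k$. So for some $i,j$, there is a class
$\xi\in\ext^2_{H_n}(\C_i,\C_j)$ of weight $k$ whose image in
$\ext^2_{H_m}(\C_i,\C_j)$ is non-zero for all $m\ge n$. Since
$\hol(\sM)$ is the union of the categories $\hol_m(\sM)$, the class
$\xi$ is non-zero in the Yoneda group of $\hol(\sM)$. The inclusion of a
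Serre subcategory is bijective on $\ext^1$, and hence injective on
$\ext^2$. So $\xi$ has non-zero image in $\ext^2(M_i,M_j)$.

Let $K$ be the kernel of $Q_{i,n}\to T_i$, and let
$Q'=\bigoplus_lE^0(Q_{l,n},K)\boxtimes Q_{l,n}$. The evaluation morphism
$Q'\to K$ is an epimorphism, since this holds after applying $\omega$.
We obtain an exact sequence
\[ 0\to L\to Q'\to Q_{i,n}\to T_i\to0 \]
in $\cat T$. The functor $\hmm_{\cat C}(Q_n,-)$ takes it to an exact
sequence of graded $H_n$-modules whose two middle terms are projective.
Hence $\xi$ is the image of an element $f\in\hmm_{\cat C}(L,T_j)$ of
weight $k$ under the iterated connecting map.

The same sequence gives an iterated connecting morphism
$\delta:E^0(L,T_j)\to E^2(T_i,T_j)$ in $\mts$, and $\omega\delta$
preserves the gradings. Up to sign, $\varepsilon^2(\omega\delta(f))$ is
the image of $\xi$ in $\ext^2(M_i,M_j)$, so $\omega\delta(f)\neq0$.
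Therefore $k$ is a weight of $E^2(T_i,T_j)$, and $k\le b$ by theorem
\ref{t:bound}.
\end{proof}

\begin{cor} \label{c:cone}
Let $M$ be a semisimple holonomic $\sD_X$-module whose simple summands
have supports of dimension at most $d$ and generic ranks at most $r$.
The commutative hull of $M$ is the complete local ring at the origin of
a closed subscheme of $\ext^1(M,M)$ defined by weighted homogeneous
polynomials. The coordinates have positive weights, and the polynomials
have weighted degree at most $2d+r^2-1$.
\end{cor}
\begin{proof}
Write $M=\bigoplus_iM_i^{n_i}$, and let $A=F/J$ be as above. The
$F$-module structures on $\bigoplus_i\C_i^{n_i}$ that extend the action
of $\C^p$ form an affine space isomorphic to $\ext^1(M,M)$. The
$A$-module structures form the closed subscheme defined by the matrix
entries of the relations. By proposition \ref{p:hull}, flat deformations
of $M$ over a commutative local Artinian algebra $R$ correspond to the
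$R$-points of this subscheme centred at the origin, modulo the kernel of
$\prod_iGL_{n_i}(R)\to\prod_iGL_{n_i}(\C)$. Elements of this kernel lift
along surjections, and they act trivially on tangent vectors.
\end{proof}

\section{Duality for holonomic D-modules} \label{s:dual}

The Hermitian adjoint is only defined on morphisms of twistor D-modules,
and most morphisms in $\cat C$ are not of this kind. We first extend it
to $\cat C$, and then to $\hol(X)$.

\begin{prop} \label{p:sigma}
There is an antilinear equivalence $\sigma:\cat C^{op}\to\cat C$ with
$\sigma(T)=T^*$. It preserves the weights of morphisms, and agrees with
the Hermitian adjoint on morphisms of $\cat T$.
\end{prop}
\begin{proof}
A morphism $F:V\boxtimes T\to T'$ in $\cat T$ has an adjoint
$T'^*\to V^*\boxtimes T^*$. By duality in $\mts$, this corresponds to a
morphism $F^{\dagger}:V^{\dagger}\boxtimes T'^*\to T^*$. The map
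$F\mapsto F^{\dagger}$ is a bijection, natural in $V$. So it induces an
isomorphism of representing objects
$E^0(T,T')^{\dagger}\cong E^0(T'^*,T^*)$. We define $\sigma$ on
morphisms as the composition
\[ \omega E^0(T,T')\xrightarrow{\ \gamma\ }
\omega\bigl(E^0(T,T')^{\dagger}\bigr)\cong\omega E^0(T'^*,T^*). \]
It is antilinear, bijective and graded. Since $\gamma$ is natural, we
have
\begin{equation} \label{e:sigma}
\sigma\bigl(\omega F(v\otimes-)\bigr)=
\omega F^{\dagger}(\gamma(v)\otimes-)
\end{equation}
for all $V$, $F$ and $v\in\omega V$. The case $V=\sO$ shows that
$\sigma$ agrees with the adjoint on $\cat T$.

By proposition \ref{p:eps}, any two composable morphisms in $\cat C$
have the form $f=\omega F(v\otimes-)$ and $f'=\omega F'(v'\otimes-)$.
Then $f'f$ is given by $G=F'\circ(1\boxtimes F)$ and $v'\otimes v$. By
(T5), we have $G^{\dagger}=F^{\dagger}\circ(1\boxtimes F'^{\dagger})$
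under the identification of $(V'\otimes V)^{\dagger}$ with
$V^{\dagger}\otimes V'^{\dagger}$. Since $\gamma$ is compatible with
tensor products, (\ref{e:sigma}) gives
$\sigma(f'f)=\sigma(f)\sigma(f')$.
\end{proof}

\begin{lem} \label{l:extend}
Let $\cat C$ be a full additive subcategory of an essentially small
Abelian category $\cat A$. Assume that every object of $\cat A$ is both
a quotient and a subobject of objects of $\cat C$. Then every additive
equivalence $\cat C^{op}\to\cat C$ extends to an equivalence
$\cat A^{op}\to\cat A$.
\end{lem}
\begin{proof}
For $M\in\cat A$, let $h_M$ be the restriction of $\hmm(-,M)$ to
$\cat C$, viewed as a presheaf of Abelian groups. The functor
$M\mapsto h_M$ is left exact and faithful. To see that it is full, let
$\eta:h_M\to h_{M'}$ be given, and choose an exact sequence
$C_1\to C_0\xrightarrow{\pi}M\to0$ with $C_0,C_1\in\cat C$. Then
$\eta(\pi)$ vanishes on $C_1$, so $\eta(\pi)=f\pi$ for some
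$f:M\to M'$. Given $g:C\to M$ with $C\in\cat C$, cover $C\times_MC_0$ by
an object of $\cat C$. This gives an epimorphism $c:C'\to C$ such that
$gc$ factors through $\pi$. Hence $\eta(g)c=fgc$, and $\eta(g)=fg$.

Every object of $\cat A$ is the kernel of a morphism in $\cat C$. So
$\cat A$ is equivalent to the category $\cat K(\cat C)$ of kernels of
morphisms between representable presheaves on $\cat C$, and this
category depends only on $\cat C$. The hypotheses are self-dual, so
$\cat A^{op}\simeq\cat K(\cat C^{op})$. An equivalence
$\cat C^{op}\to\cat C$ induces an equivalence
$\cat K(\cat C^{op})\to\cat K(\cat C)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{i:dual}]
By lemmas \ref{l:lift} and \ref{l:extend}, the functor in proposition
\ref{p:sigma} extends to an equivalence $\sigma:\hol(X)^{op}\to\hol(X)$.
It is antilinear, since every object is a quotient of an object of
$\cat C$. If $M$ is simple, then
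$\sigma(M)\cong\omega(T_M^*)\cong\omega T_M\cong M$ by (T5). An
equivalence of Abelian categories preserves Yoneda groups. So for simple
$M$ and $N$, we obtain antilinear isomorphisms
$\ext^n(M,N)\cong\ext^n(N,M)$.

It remains to construct the anti-automorphism of $A$. Fix
$n>b=2d+r^2-1$, and put
\[ B=\enm_{\cat C}(Q_n)=H_n^{op},\qquad S=\hmm_{\cat C}(Q_n,Q_n^*). \]
The functor $\sigma$ preserves $\hol_n(\sM)$, so $\sigma(P_n)$ is an
injective hull of $\bigoplus_iM_i$ in this category. Hence the right
$B$-module $S$ is an injective hull of $\C^p$. In particular,
$\dim S=\dim B$. The object $Q_n^*$ contains $\bigoplus_iT_i^*$, and the
quotient has positive weights. By (\ref{e:mult}), the weight $0$ part of
$S$ has a basis consisting of the compositions
\[ s_i:Q_n\to T_i\cong T_i^*\to Q_n^*,\qquad 1\le i\le p. \]
These elements also span the socle of $S$.

Let $t:S\to\C$ be the linear form with $t(s_i)=1$ that vanishes in
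non-zero weights. The $B$-linear map $S\to B^{\vee}$ given by
$s\mapsto t(s\circ-)$ is injective on the socle, and therefore
bijective. So for each $h\in B$, there is a unique $\theta(h)\in B$ such
that
\[ t(\sigma(h)\,s)=t(s\,\theta(h))\quad\text{for all }s\in S. \]
The map $\theta$ is antilinear, preserves weights and fixes each $e_i$.
It reverses products, since
\[ t(\sigma(hh')s)=t(\sigma(h')\sigma(h)s)=t(\sigma(h)s\,\theta(h'))=
t(s\,\theta(h')\theta(h)). \]
If $\theta(h)=0$, then $t(\sigma(h)sh')=0$ for all $s$ and $h'$. This
gives $\sigma(h)S=0$, and so $h=0$. Hence $\theta$ is bijective.

Thus $\theta$ induces a graded antilinear anti-automorphism of
$H_n/(H_n)_{>b}=A/A_{>b}$. The generators and relations of $A$ have
degree at most $b$, so this map and its inverse extend uniquely to $A$.
\end{proof}

A Serre subcategory of $\hol(X)$ is determined by its simple objects, so
it is preserved by $\sigma$. This has the following consequences.

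\begin{cor} \label{c:perv}
\begin{enumerate}
\item For every holonomic $\sD_X$-module, there is a holonomic
$\sD_X$-module with the opposite lattice of submodules, such that
corresponding simple subquotients are isomorphic.
\item The category of complex perverse sheaves on any quasi-projective
complex variety has an antilinear anti-equivalence that fixes every
simple object.
\item For every semisimple complex local system $V$ on $X$ and every
$n$, we have $\dim\ch^n(X,V)=\dim\ch^n(X,V^{\vee})$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), apply $\sigma$. For (2), embed the variety as a closed subset
$Z$ of a smooth quasi-projective variety $X$. By the Riemann--Hilbert
correspondence, perverse sheaves on $Z$ correspond to the regular
holonomic $\sD_X$-modules supported on $Z$, and these form a Serre
subcategory. For (3), apply theorem \ref{i:dual} to $\sO_X$ and the
regular connections associated with the simple summands of $V$.
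\end{proof}

\section{Examples and calculations of Ext quivers} \label{s:example}

We first give three examples that show the scope of theorems
\ref{i:hull} and \ref{i:dual}.

\begin{exc}
If $d=r=1$, then the bound in theorem \ref{i:hull} is $2$. So any family
of simple holonomic modules of generic rank one, supported on curves and
points, has a hull with quadratic relations. The curves may be singular
and the connections irregular. The bound is attained by the relation
$t_1t_2-t_2t_1$ found in \cite{erik10}. We do not know the optimal bound
for general $d$ and $r$.
\end{exc}

\begin{exc}
The relations need not be quadratic, as a standard example shows. Let
$X$ be the complement of the zero section in a line bundle of degree one
on an elliptic curve. Then $\pi_1(X)$ is the integral Heisenberg group,
and $\hol(\{\sO_X\})$ is the category of its unipotent representations.
By proposition \ref{p:hull}, the hull of $\sO_X$ is the completed group
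algebra
\[ \C\langle\!\langle t_1,t_2\rangle\!\rangle/
\bigl([t_1,[t_1,t_2]],\,[t_2,[t_1,t_2]]\bigr). \]
\end{exc}

\begin{exc}
Theorem \ref{i:dual} fails for compact complex manifolds. Let
$g\in SL_3(\Z)$ have a real eigenvalue $\alpha>1$ and two non-real
eigenvalues. The associated surface of Inoue \cite{ino74} has
fundamental group $\Gamma=\Z^3\rtimes_g\Z$. For $\lambda\ne1$, let
$\C_{\lambda}$ be the character that is trivial on $\Z^3$ and maps the
generator of $\Z$ to $\lambda$. Then
$\ch^1(\Gamma,\C_{\lambda})=\hmm(\Z^3,\C_{\lambda})^{\Z}$, which is
non-zero exactly when $\lambda$ is an eigenvalue of $g$. Since
$\alpha^{-1}$ is not an eigenvalue, we have
$\ext^1_{\Gamma}(\C,\C_{\alpha})\ne0$ and
$\ext^1_{\Gamma}(\C_{\alpha},\C)=0$.
\end{exc}

Finally, we determine which quivers occur.

\begin{proof}[Proof of theorem \ref{i:quiver}]
Holonomic modules over the $n$'th Weyl algebra are the holonomic
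D-modules on $\mathbf A^n$. So the condition is necessary by theorem
\ref{i:dual}.

Conversely, let $(a_{ij})$ be a symmetric $p\times p$ matrix of
non-negative integers. Let $G=S_3\times\dots\times S_3$, with $p$
factors. Let $V_i$ and $\chi_i$ be the two-dimensional irreducible
representation and the sign character of the $i$'th factor. Then $V_i$
is self-dual, and $V_i\otimes V_i\cong\C\oplus\chi_i\oplus V_i$. It
follows that the representation
\[ W=\bigoplus_{i<j}(V_i\otimes V_j)^{\oplus a_{ij}}\ \oplus\
\bigoplus_i\chi_i^{\oplus a_{ii}} \]
satisfies $\dim\,(W\otimes\hmm(V_i,V_j))^G=a_{ij}$ for all $i,j$.

The representation $W$ is defined over $\Z$. So there is an algebraic
torus $\mathbf T$ with an action of $G$ such that
$\ch^1(\mathbf T,\C)\cong W$. Choose an embedding
$G\subseteq SL_m(\C)$, and let $G$ act on $SL_m(\C)$ by translations.
Then $G$ acts freely on the connected variety
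$Y=\mathbf T\times SL_m(\C)$, we have $\ch^1(Y,\C)\cong W$, and $X=Y/G$
is smooth and affine. The $V_i$ define pairwise non-isomorphic
irreducible regular connections $M_i$ on $X$, and
\[ \ext^1(M_i,M_j)\cong\bigl(\ch^1(Y,\C)\otimes\hmm(V_i,V_j)\bigr)^G \]
has dimension $a_{ij}$. Choose a closed embedding
$X\subseteq\mathbf A^n$. By Kashiwara's equivalence, the direct image
identifies $\hol(X)$ with a Serre subcategory of $\hol(\mathbf A^n)$. So
the direct images of the $M_i$ are simple holonomic modules over the
Weyl algebra with the given Ext quiver.
\end{proof}

\end{document}
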